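\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\hw}{h_{\rm w}}
\newcommand{\hpw}{h_{\rm pw}}
\newcommand{\tw}{\tau_{\rm w}}

\title{First order wetting and the prewetting line\\ in the Ising model in three and more dimensions}
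\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the nearest neighbor Ising model on a half-space of $\Z^d$, $d\ge3$, with coupling $K$ and field $h$ in the boundary layer. We prove that at every temperature below the critical one, the wetting transition is of first order as soon as $K$ is large enough: the wall stays almost entirely dry up to the wetting point, and is completely wet beyond it. We also show that a continuous prewetting line, along which a thin and a thick film coexist, issues from the wetting point tangentially to bulk coexistence. This establishes the first order scenario predicted by Cahn and by Nakanishi and Fisher. The proof uses no expansion in the bulk. It rests on a multiscale comparison with metastable states, and on a bound for the finite size correction to the surface tension which holds at all subcritical temperatures.
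\end{abstract}

\section{Introduction and main results}

\subsection{Definition of the model}

Let $d\ge3$, $D:=d-1$ and $\mathbb H:=\Z^D\times\{0,1,2,\dots\}$. We call $\Z^D\times\{z\}$ the \emph{layer} $z$, and layer $0$ the \emph{wall}. We study the spins $\sigma\in\{-1,+1\}^{\mathbb H}$ with formal Gibbs weight
\begin{equation}\label{weight}
\exp\Big(K\sum_{xy\subset{\rm wall}}\sigma_x\sigma_y+\beta\sum_{xy\not\subset{\rm wall}}\sigma_x\sigma_y+h\sum_{x\in{\rm wall}}\sigma_x-\lambda\sum_{x\notin{\rm wall}}\sigma_x\Big),
\end{equation}
where $xy$ runs over nearest neighbor edges, $K\ge0$, $h\in\R$ and $\lambda\ge0$. Throughout the paper we fix $\beta>\beta_c(d)$, so that the spontaneous magnetization $m^*$ of the model on $\Z^d$ is positive.

We denote by $\mu^\pm_{h,\lambda}$ the Gibbs states obtained with $\pm$ boundary conditions, and we drop $\lambda$ when it vanishes. For an integer $z$, we write $\sigma_z$ for the spin at the site $(0,z)$. In particular $\sigma_0$ is a spin of the wall.

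In the lattice gas language the plus phase is a liquid and the minus phase is its vapor. The two coexist at $\lambda=0$, while for $\lambda>0$ only the vapor is stable. The state $\mu^-_{h,\lambda}$ describes the vapor in contact with a wall which, for $h>0$, prefers the liquid.

Random walk models of wetting, such as the $\delta$-pinning model \cite{DGZ} and the strip model \cite{Soh,DO}, replace the liquid--vapor interface by the graph of a walk. They are effective descriptions of \eqref{weight} for $d=2$, and their transition is continuous. Here we ask about the order of the transition in the lattice gas itself, in the physical dimension and above.

\subsection{The free energy}

Let $\mu^\pm_{N,L}$ and $Z^\pm_{N,L}$ be the Gibbs measure and the partition function of \eqref{weight} on the slab $(\Z/N\Z)^D\times\{0,\dots,L-1\}$, when layer $L$, the \emph{ceiling}, is frozen to $\pm1$. For $\lambda=0$ and $h\ge0$ the wall tension is
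\begin{equation}\label{deftw}
\tw(h):=\lim_{L\to\infty}\lim_{N\to\infty}\frac1{N^D}\log\frac{Z^+_{N,L}}{Z^-_{N,L}} .
\end{equation}
The existence of the limits is recalled in Section \ref{rep}. We write $\tau_L$ for the inner limit when the wall is frozen to $+1$. Then $\tau:=\lim_L\tau_L$ is the usual surface tension \cite{MMR}, which is positive because $\beta>\beta_c$ \cite{LP}. The free energy which the interface gains by binding to the wall is
\begin{equation}
F(h):=\tau-\tw(h).
\end{equation}
It is continuous, non-negative and non-increasing, and $F(0)=\tau$ by symmetry.

\begin{definition}
The model is \emph{localized} (partial wetting) if $F(h)>0$, and \emph{delocalized} (complete wetting) otherwise. The \emph{wetting point} is $\hw:=\inf\{h\ge0:F(h)=0\}$. The transition is \emph{of first order} if $F$ is not differentiable at $\hw$.
\end{definition}

This framework is due to Fr\"ohlich and Pfister \cite{FP1,FP2}. They showed that $F'(h)=\mu^-_h(\sigma_0)-\mu^+_h(\sigma_0)$ almost everywhere, so that $-F'/2$ plays the role of the contact fraction of the interface. They also showed that the Gibbs state is unique for $h>\hw$.

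\subsection{The order of the transition}

\begin{theorem}\label{main}
Let $d\ge3$, $\beta>\beta_c(d)$ and $\varepsilon\in(0,1)$. There is $K_0=K_0(d,\beta,\varepsilon)$ such that for every $K\ge K_0$ the wetting transition is of first order. More precisely,
\[
\frac\tau2\le\hw\le\frac\tau{2(1-\varepsilon)},
\]
and the following hold.
\begin{enumerate}
\item If $0\le h\le\hw$, then $\mu^-_h(\sigma_0)\le-1+\varepsilon$ and
\begin{equation}\label{linear}
2(1-\varepsilon)(\hw-h)\le F(h)\le2(\hw-h).
\end{equation}
\item If $h>\hw$, then $F(h)=0$, $\mu^-_h=\mu^+_h$ and $\mu^-_h(\sigma_0)\ge1-\varepsilon$.
\end{enumerate}
\end{theorem}

In particular Young's contact angle, defined by $\cos\theta=\tw/\tau$, vanishes like $\sqrt{\hw-h}$.

A Peierls argument shows that the magnetization of the wall jumps at some field $h_*$. The content of Theorem \ref{main} is the equality $h_*=\hw$. A priori, the jump could produce a thick but finite film, which would unbind only at a slightly larger field. To exclude this we have to show that, immediately after the jump, the wall cannot hold the interface at any distance, however large. The obstacle is that at $h_*$ dry patches of every size cost only their perimeter, and each of them attracts the interface.

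Our second result continues the transition away from bulk coexistence.

\begin{theorem}\label{prewet}
In the setting of Theorem \ref{main}, there is a continuous non-decreasing function $\hpw:[0,\infty)\to\R$, with $\hpw(0)=\hw$, which has the following properties.
\begin{enumerate}
\item One has $\mu^-_{h,\lambda}(\sigma_0)\le-1+\varepsilon$ for $h\le\hpw(\lambda)$, and $\mu^-_{h,\lambda}(\sigma_0)\ge1-\varepsilon$ for $h>\hpw(\lambda)$. Hence two distinct Gibbs states coexist at $(\hpw(\lambda),\lambda)$:
\[
\mu^{\rm thin}_\lambda:=\mu^-_{\hpw(\lambda),\lambda}\qquad\text{and}\qquad\mu^{\rm thick}_\lambda:=\lim_{h\downarrow\hpw(\lambda)}\mu^-_{h,\lambda}.
\]
\item The thick film becomes infinite at the wetting point: $\mu^{\rm thick}_\lambda\to\mu^+_{\hw}$ weakly as $\lambda\downarrow0$.
\item The line is tangent to bulk coexistence: $(\hpw(\lambda)-\hw)/\lambda\to\infty$ as $\lambda\downarrow0$.
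\end{enumerate}
\end{theorem}

First order wetting and the prewetting line were predicted by Cahn \cite{Cahn} and by Ebner and Saam \cite{ES}, and the tangency by Hauge and Schick \cite{HS}. Nakanishi and Fisher \cite{NF} predicted from Landau theory that they occur in Ising systems with an enhanced surface coupling, and Binder and Landau \cite{BL} observed first order wetting in simulations of \eqref{weight} for $d=3$. To our knowledge none of this had been proved for the Ising model.

The hypothesis $d\ge3$ is necessary. For $d=2$, the exact solutions of Abraham \cite{Ab} and of Wu, Abraham and Indekeu \cite{WAI} give a second order transition for every finite $K$. For large $K$ that transition looks discontinuous outside a window which is exponentially small in $K$, so the order cannot be read off from the limit $K\to\infty$. First order unbinding is known in other settings, for instance in the plane with an additional defect line \cite{FSP}, and for a chain with Laplacian interaction \cite{CD}.

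For $d\ge3$ the closest work is \cite{FP1,FP2}, which contains bounds on $\hw$ and a proof of the first layering transition at low temperature. See \cite{IV} for a survey. Lacoin \cite{Lac} determined the critical behavior of the low temperature solid-on-solid model, whose transition is continuous. Ge, Li, Mei and Xia \cite{GLMX} recently proved sharpness and exponential decay of correlations for \eqref{weight} at $h=\lambda=0$.

Our theorems apply whether the interface is rigid or rough. They have two limitations. We say nothing about the order of the transition for moderate $K$, such as $K=\beta$. We also do not show that $K_0$ stays bounded as $\beta\downarrow\beta_c$; the only constant in the proof which we do not control in that limit is the one in Proposition \ref{slab}.

\subsection{Organization of the paper}

The main step is an estimate on the \emph{difference} between the plus state and a state whose wall is mostly plus. We show that this difference is much smaller on the wall than on layer $1$, even if both are extremely small. This allows us to trade a large increase of $h$ against a slight weakening of the bonds between the wall and the bulk, and so to reach a model which is easily seen to be wet. Comparing two partial derivatives in this way is the method of Aizenman and Grimmett \cite{AG}.

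\begin{itemize}
\item[-] Section \ref{prelim} collects correlation inequalities, writes $F$ as a difference of convex functions, and states the finite size bound on the surface tension (Proposition \ref{slab}).
\item[-] Section \ref{dich} shows that the wall is either mostly plus or mostly minus, and defines $h_*$.
\item[-] Section \ref{loc} treats $h\le h_*$ and reduces Theorem \ref{main} to the identity $F(h_*)=0$.
\item[-] Section \ref{deloc} proves this identity by means of the key estimate, Lemma \ref{key}.
\item[-] Section \ref{pw} proves Theorem \ref{prewet}.
\item[-] Appendix \ref{app} proves Proposition \ref{slab}.
\end{itemize}

\section{Preliminary facts}\label{prelim}

\subsection{Notation and terminology}

The constants $c,C>0$ depend only on $d$ and $\beta$. We assume, as we may, that $\varepsilon\le1/10$ and $K\ge\beta$. A statement made ``for $K$ large'' is uniform in all fields and all length scales. The integer $N$ runs over powers of $2$.

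We need one auxiliary parameter: the edges between layers $0$ and $1$ are given a coupling $J\in[\beta/2,\beta]$. The model \eqref{weight} is the case $J=\beta$, and all estimates are uniform in $J$.

A state is \emph{invariant} if it is invariant under horizontal translations. We write $\nu\le\mu$ for stochastic domination, and $\mu^\xi_\Lambda$ for the Gibbs measure in $\Lambda$ with boundary condition $\xi$.

We use the FKG, Griffiths and GHS inequalities and their standard consequences freely; see \cite{FV}. Thus $\mu^-$ is the minimal Gibbs state. It is invariant and tail trivial, non-decreasing and left-continuous in $h$, and non-increasing in $\lambda$. It is the limit, as $L\to\infty$, of the minimal states of the infinite slab $\Z^D\times\{0,\dots,L-1\}$ with a minus ceiling. The symmetric statements hold for $\mu^+$.

\subsection{Correlation inequalities}

Consider two Ising models on the same finite graph, with the same non-negative couplings, and with fields satisfying $g_x\ge|g'_x|$. Frozen spins count as infinite fields. With primes referring to the second model, the inequalities of Ginibre \cite{Gin} and Lebowitz \cite{Leb} state that
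\begin{align}
\Big\langle\prod_{x\in A}\sigma_x\Big\rangle&\ge\Big|\Big\langle\prod_{x\in A}\sigma_x\Big\rangle'\Big|\qquad\text{for every set $A$},\label{gin}\\
\Cov(\sigma_x,\sigma_y)&\le\Cov'(\sigma_x,\sigma_y).\label{leb}
\end{align}
By \eqref{gin}, the ratio $Z/Z'$ increases when a coupling is increased, or a non-negative field is added, in both models. By \eqref{leb}, the difference $\langle\sigma_x\rangle-\langle\sigma_x\rangle'$ decreases when a non-negative field is added in both models.

For $\lambda=0$ and an invariant Gibbs state $\nu$, we write
\[
\Delta(\varphi):=\mu^+(\varphi)-\nu(\varphi),
\]
where $\mu^+$ has the same parameters as $\nu$.

\begin{lemma}\label{fe}
One has $\Delta(\sigma_z)\le C^{z+1}\Delta(\sigma_1)$ for every $z\ge0$. If $\Delta(\sigma_0)=0$ or $\Delta(\sigma_1)=0$, then $\nu=\mu^+$.
\end{lemma}

\begin{proof}
The mean of $\sigma_x$ is the mean of the hyperbolic tangent of the local field at $x$. If $x$ is not on the wall, this field is bounded by $2d\beta$, and each neighbor enters it with a coefficient at least $\beta/2$. A monotone coupling of $\nu\le\mu^+$ then gives $\Delta(\sigma_x)\ge c\,\Delta(\sigma_y)$ for every neighbor $y$ of $x$. This proves the first claim. For $x$ on the wall the same inequality holds with a constant depending also on $K$ and $h$. The second claim follows, since ordered measures with equal one-site marginals coincide.
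\end{proof}

\subsection{A representation of the free energy}\label{rep}

Let $\cA_\pm$ be the event that all spins in layers $0$ and $1$ equal $\pm1$. For $L\ge2$ we set
\[
\pi^\pm_L(h,J,\lambda):=h+J-\lim_{N\to\infty}N^{-D}\log\mu^\pm_{N,L}(\cA_+).
\]
This differs from the slab pressure $\lim_NN^{-D}\log Z^\pm_{N,L}$ by a term independent of $(h,J)$. It is therefore convex in $(h,J)$, and the means of $\sigma_0$ and $\sigma_0\sigma_1$ under any invariant Gibbs state of the infinite slab form a subgradient.

By FKG, $\pi_L^+\le\pi^-_L$, the former is non-decreasing in $L$, and the latter is non-increasing in $L$. Let $\pi^\pm=\pi^\pm_\infty$ be their limits. Then
\begin{equation}\label{subg}
\big(\mu^\pm(\sigma_0),\mu^\pm(\sigma_0\sigma_1)\big)\ \text{is a subgradient of the convex function}\ (h,J)\mapsto\pi^\pm.
\end{equation}
For $\lambda=0$, the inner limit in \eqref{deftw} equals $\pi_L^+-\pi_L^-+\tau_{L-1}$. Hence, for any $J$,
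\begin{equation}\label{Frep}
F(h,J)=\pi^-(h,J,0)-\pi^+(h,J,0)\ge0 .
\end{equation}

To measure the effect of the ceiling and of the bulk field, we set
\[
\psi_L(\lambda):=2h+\lim_{N\to\infty}N^{-D}\log\frac{\mu^-_{N,L}(\cA_-)}{\mu^-_{N,L}(\cA_+)} .
\]
This function does not depend on $K,h,J$, and $\psi_L(0)=\tau_{L-1}$. At finite $N$ its derivative is
\[
\sum_{z=1}^{L-1}\big[\mu^-_{N,L}(\sigma_z\mid\cA_+)-\mu^-_{N,L}(\sigma_z\mid\cA_-)\big].
\]
This lies in $[0,2L]$, and it is non-increasing in $\lambda$ by \eqref{leb}, applied after a global spin flip. So $\psi_L$ is concave and non-decreasing, and $\psi_L(\lambda)\le\tau_{L-1}+2L\lambda$.

Lowering the minus ceiling or raising $\lambda$ makes $\cA_+$ less likely and $\cA_-$ more likely. Therefore $\psi_L$ decreases to a limit $\psi=\psi_\infty$ with $\psi(0)=\tau$, and
\begin{equation}\label{sandwich}
0\le\pi^-_L(h,J,\lambda')-\pi^-_{L'}(h,J,\lambda)\le\psi_L(\lambda')-\psi_{L'}(\lambda)\qquad(L\le L'\le\infty,\ \lambda\le\lambda').
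\end{equation}
The function $\psi$ is concave, non-decreasing and upper semicontinuous, so it is continuous on $[0,\infty)$.

We need a rate for the convergence $\tau_L\downarrow\tau$. The following bound is proved in Appendix \ref{app}.

\begin{proposition}\label{slab}
For $d\ge3$ and $\beta>\beta_c$, one has $0\le\tau_L-\tau\le CL^{3/2-d}$ for all $L\ge1$.
\end{proposition}

\section{A dichotomy on the wall}\label{dich}

In this section $h\in\R$ and $\lambda\ge0$ are arbitrary. We identify the wall with $\Z^D$, or with the torus.

We use the chessboard estimate \cite{FILS,Bis} in the following form. Suppose that the torus is tiled by $M$ congruent cubes, with an even number in each direction, and that a measure is reflection positive in the vertical planes bounding them. Let $E$ be an event in one cube which is invariant under the reflections of that cube. Then the probability that $E$ occurs in $m$ given cubes is at most the probability that it occurs in all cubes, raised to the power $m/M$. The measures $\mu^\pm_{N,L}$ are reflection positive in all vertical coordinate planes, both through sites and through midpoints of edges.

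An edge is \emph{broken} if its two spins differ.

\begin{lemma}\label{peierls}
Let $\kappa:=2^{1-D}/D$ and let $K$ be large. Under $\mu^\pm_{N,L}$ and under $\mu^\pm$, for every finite set $\Gamma$ of edges of the wall,
\begin{equation}\label{P}
\bP[\text{all edges of $\Gamma$ are broken}]\le e^{-\kappa K|\Gamma|}.
\end{equation}
\end{lemma}

\begin{proof}
If every unit cube of the wall contains a broken edge, there are at least $2^{1-D}N^D$ broken edges. Replace the configuration of the wall by the constant one favored by $h$. This loses at most a factor $e^{2\beta N^D}$ on the vertical edges, and the map is at most $2^{N^D}$ to one. So this event has probability at most $(2e^{2\beta}e^{-2^{2-D}K})^{N^D}$. The edges of $\Gamma$ belong to at least $|\Gamma|/D$ distinct unit cubes, and the chessboard estimate gives \eqref{P} on the torus.

At any $h'$ where $\pi^\pm_L$ is differentiable in $h$, the minimal and maximal states of the infinite slab have the same wall magnetization, and hence the same law on the wall. This law is then the limit of the torus laws, so it satisfies \eqref{P}. We obtain $\mu^-$ by letting $h'\uparrow h$ along such values and then $L\to\infty$. For $\mu^+$ we let $h'\downarrow h$.
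\end{proof}

For $n$ a power of $2$, an \emph{$n$-block} is a subset $nv+\{0,\dots,n-1\}^D$ of the wall, with $v\in\Z^D$. Let $f(Q)$ be the fraction of minus spins in the block $Q$, and put $\delta:=2^{-D-2}$. We say that $Q$ is \emph{mixed} if $\delta\le f(Q)\le1-\delta$. Finally we set
\[
\delta':=\frac{\delta}{2D},\qquad a:=\frac{\kappa\delta'}8\,K .
\]

\begin{lemma}\label{mixed}
For $K$ large, under any law satisfying \eqref{P}, the probability that $m$ given distinct $n$-blocks are all mixed is at most $e^{-3anm}$.
\end{lemma}

\begin{proof}
Let $Q$ be mixed. The indicator of the minus sites, at a uniform point of $Q$, has variance at least $\delta/2$. By the Efron--Stein inequality, it has variance at least $\delta'$ along some coordinate line of $Q$. This line contains at least $\delta'n$ spins of each sign. View it as a row of a two-dimensional $n\times n$ section of $Q$, chosen by a fixed rule.

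The duals of the broken edges of the section decompose into edge-disjoint simple curves, each of which is closed or has both ends on the boundary of the section. Two spins differ if and only if an odd number of these curves separate them.

A curve of length $k<n$ leaves at least one row and all but at most $k$ columns uncut. The uncut columns are joined by the uncut row, so they lie on one side of the curve. Thus all but at most $k$ sites of our line lie on one side of the curve, and this is trivially true for $k\ge n$ as well. It follows that the curves which cross the line have total length at least $\delta'n$.

Attach each of these curves to one edge of the line which it crosses. At most $6^k$ curves of length $k$ cross a given edge, and $Q$ has $Dn^{D-1}$ lines. Distinct blocks have no common edge, so \eqref{P} bounds the probability in question by the $m$-th power of
\[
Dn^{D-1}e^{-\kappa K\delta'n/2}\Big(1+\sum_{k\ge1}6^ke^{-\kappa Kk/2}\Big)^n\le Dn^{D-1}2^ne^{-4an}\le e^{-3an}.\qedhere
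\]
\end{proof}

\begin{definition}
An invariant state $\nu$ is \emph{of type $+$} if $\nu(f(Q)\ge\delta)\le2e^{-3an}$ for every $n$ and every $n$-block $Q$. It is \emph{of type $-$} if its spin flip is of type $+$.
\end{definition}

Both properties are preserved by weak limits, and an invariant state which dominates a state of type $+$ is of type $+$. Taking $n=1$, we see that a state of type $\pm$ satisfies $\pm\nu(\sigma_0)\ge1-\varepsilon$ for $K$ large.

\begin{proposition}\label{hstar}
For $K$ large there is $h_*(J,\lambda)\in\R$ such that $\mu^-$ is of type $-$ for $h\le h_*(J,\lambda)$ and of type $+$ for $h>h_*(J,\lambda)$. If $\lambda=0$ and $h\ge0$, then $\mu^+$ is of type $+$.
\end{proposition}

\begin{proof}
Let $Q_k:=\{0,\dots,2^k-1\}^D$. If $f(Q_k)>1-\delta$, then $f(Q_{k+1})\ge\delta$, and the same is true with the two signs exchanged. So if none of the blocks $Q_k$, $k\ge j$, is mixed, then $f(Q_k)<\delta$ for all of them or $f(Q_k)>1-\delta$ for all of them. Under $\mu^\pm$, Lemma \ref{mixed} shows that this happens with probability at least $1-2e^{-3a2^j}$.

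Which alternative holds for large $k$ is a tail event. Hence each of $\mu^\pm$ is of type $+$ or of type $-$. The statement on $\mu^-$ follows from monotonicity and left-continuity in $h$, because $\mu^-(\sigma_0)$ has the sign of $h$ when $|h|>2DK+\beta$. The statement on $\mu^+$ follows from $\mu^+(\sigma_0)\ge0$.
\end{proof}

\section{The localized phase}\label{loc}

Let $J=\beta$, $\lambda=0$ and $h_*:=h_*(\beta,0)$. At $h=0$ the state $\mu^-$ is the spin flip of $\mu^+$, so $h_*\ge0$. By \eqref{subg} and \eqref{Frep},
\begin{equation}\label{Fint}
F(h)-F(h')=\int_h^{h'}\big[\mu^+_u(\sigma_0)-\mu^-_u(\sigma_0)\big]\,du .
\end{equation}
By Proposition \ref{hstar}, the integrand lies in $[2(1-\varepsilon),2]$ for $0\le u\le h_*$. In particular the model is localized for $0\le h<h_*$. In the next section we prove that
\begin{equation}\label{goal}
F(h_*)=0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}, given \eqref{goal}]
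We get $\hw=h_*$, and the first point follows from \eqref{Fint} and Proposition \ref{hstar}. Taking $h=0$ in \eqref{linear} gives the bounds on $\hw$.

For $u>\hw$ the integrand in \eqref{Fint} vanishes almost everywhere. It is non-negative, and non-increasing by \eqref{leb}, so it vanishes for every $u>\hw$. Lemma \ref{fe} and Proposition \ref{hstar} now give the second point.
\end{proof}

\section{The delocalized phase}\label{deloc}

\subsection{The key estimate and its consequence}

We first state the key estimate and deduce \eqref{goal} from it. Its proof occupies Sections \ref{meta}--\ref{proofkey}.

\begin{lemma}\label{key}
Let $\eta>0$, and let $K$ be large depending on $\eta$. Let $\lambda=0$ and $h\ge h_*(J,0)$, and let $\nu$ be an invariant Gibbs state of type $+$. Then
\[
\Delta(\sigma_0)\le\eta\,\Delta(\sigma_1)\qquad\text{and}\qquad\big|\Delta(\sigma_0\sigma_1)-\Delta(\sigma_1)\big|\le\eta\,\Delta(\sigma_1).
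\]
\end{lemma}

We also need a model with $J<\beta$ which is wet for every $K$.

\begin{lemma}\label{endpoint}
There are $T>0$ and $\vartheta\in(0,1/10]$, depending only on $d$ and $\beta$, such that $\vartheta T\le\beta/2$ and $F(h,\beta-\vartheta T)=0$ for all $h\ge T$ and all $K\ge0$.
\end{lemma}

\begin{proof}
By \eqref{gin}, $\tw$ is non-decreasing in $K$, so we may take $K=0$. Summing over the spins of the wall then leaves a field $y$ on layer $1$, with $\tanh y=\tanh h\tanh J$. By \eqref{gin} again, $\tw$ is a non-decreasing function of $\tanh h\tanh J$.

Now consider the slab which defines $\tau_L$. Replace each horizontal edge of layer $1$ by two edges in series with coupling $\beta'$, where $\tanh^2\beta'=\tanh\beta$. This does not change $Z^+/Z^-$. Then freeze the new midpoint spins to $+1$, which can only increase the ratio. Layer $1$ has become a wall with $K=0$, $J=\beta$ and field $h_0:=\beta+2D\beta'$. For these parameters, therefore, $\tw\ge\tau$.

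It follows that $F(h,J)=0$ whenever $\tanh h\tanh J\ge\tanh h_0\tanh\beta$. Take $T:=h_0+1$ and $\vartheta$ small enough.
\end{proof}

We fix $\eta:=\vartheta/4$ and $V:=\sigma_0-\vartheta\sigma_0\sigma_1$. In the setting of Lemma \ref{key},
\begin{equation}\label{DV}
\Delta(V)\le\big(\eta-\vartheta(1-\eta)\big)\Delta(\sigma_1)\le-\frac\vartheta2\,\Delta(\sigma_1)\le0 .
\end{equation}

\begin{proof}[Proof of \eqref{goal}]
Let $h>h_*$, and consider the parameters $P_t:=(h+t,\beta-\vartheta t)$ for $0\le t\le T$. By \eqref{subg}, $\mu^\pm_{P_t}(V)$ is a subgradient of the convex function $t\mapsto\pi^\pm(P_t,0)$. In particular $\mu^-_{P_t}(V)$ is non-decreasing in $t$, so that
\[
\mu^-_{P_t}(\sigma_0)\ge\mu^-_{P_0}(\sigma_0)-2\vartheta>0 .
\]
By Proposition \ref{hstar}, $\mu^-_{P_t}$ is of type $+$ and $h+t>h_*(\beta-\vartheta t,0)$. So \eqref{DV} applies to $\nu=\mu^-_{P_t}$, and for almost every $t$,
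\[
\frac d{dt}F(P_t)=-\Delta(V)\ge0 .
\]
The function $F$ is Lipschitz and non-negative, and $F(P_T)=0$ by Lemma \ref{endpoint}. Hence $F(P_t)=0$ on $[0,T]$. Letting $h\downarrow h_*$, we obtain
\begin{equation}\label{wetpath}
F(h_*+t,\beta-\vartheta t)=0\qquad(0\le t\le T),
\end{equation}
which contains \eqref{goal}.
\end{proof}

\subsection{A metastable reference measure}\label{meta}

By Lemma \ref{fe}, a discrepancy at height $n$ is at most $C^{n+1}$ times a discrepancy on layer $1$. So we aim to show that a dry patch of size $n$ in wet surroundings has probability at most $e^{-an}$, uniformly over the boundary conditions on a box of height $n$.

The worst boundary condition is a minus ceiling, under which the wet wall may be only metastable. We keep it wet by a constraint, as with the restricted ensembles of \cite{BKL}.

Until the end of Section \ref{deloc} we fix $J$ and $h\ge h_*(J,0)$, and $\mu^\xi_\Lambda$ refers to the model with parameters $(h,J,0)$. For a power of two $n\ge2$, put $\lambda_n:=n^{-D}$. Let $\tilde\mu$ be the measure $\mu^-_{N,n}$ with parameters $(h-\lambda_n,J,\lambda_n)$, so that the field at every site has been lowered by $\lambda_n$. We define
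\[
\gamma:=\tilde\mu(\,\cdot\mid\cR),\qquad\cR:=\{f(Q)\le1/2\text{ for every $n$-block }Q\}.
\]

\begin{lemma}\label{gamma}
For $K$ large, for every $n$, and for all sufficiently large $N$, each $n$-block is mixed with $\gamma$-probability at most $e^{-2an}$.
\end{lemma}

\begin{proof}
Let $b:=\tau_{n-1}-\tau+2n\lambda_n$. By Proposition \ref{slab}, $bn^D\le Cn$. By \eqref{sandwich},
\[
0\le\pi^-_n(\cdot,J,\lambda_n)-\pi^-(\cdot,J,0)\le b .
\]
To the right of $h$, the slope of $\pi^-(\cdot,J,0)$ is at least $9/10$. Therefore
\[
\frac{\pi_n^-(h+4b,J,\lambda_n)-\pi_n^-(h,J,\lambda_n)}{4b}\ge\frac9{10}-\frac14>\frac12 .
\]
By convexity at finite $N$, the measure $\mu^-_{N,n}$ with parameters $(h+4b,J,\lambda_n)$ has wall magnetization at least $1/2$ for $N$ large. Under this measure, Markov's inequality shows that $f(Q)\le1/2$ with probability at least $1/2$. By FKG, $\cR$ has probability at least $2^{-M}$, where $M:=(N/n)^D$.

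Changing the wall field from $h+4b$ to $h-\lambda_n$ alters probabilities by a factor at most $e^{10bN^D}$. Thus
\[
\tilde\mu(\cR)\ge\big(2e^{10bn^D}\big)^{-M}\ge e^{-CnM}.
\]
The event $\cR$ imposes the same symmetric condition on each block. So $\gamma$ is reflection positive in the planes between the $n$-blocks. The chessboard estimate and Lemma \ref{mixed} give
\[
\gamma(Q\text{ is mixed})\le\Big(\frac{\tilde\mu(\text{all $n$-blocks are mixed})}{\tilde\mu(\cR)}\Big)^{1/M}\le e^{-3an+Cn}\le e^{-2an}.\qedhere
\]
\end{proof}

\subsection{Comparison with an arbitrary boundary condition}

Because of the constraint, $\gamma$ need not be dominated by the measures $\mu^\xi_\Lambda$. We show that a local domination nevertheless holds when the surroundings are wet. We use two copies of the system and exchange them on their disagreement set, as in the duplicated variables of \cite{Leb} and the cluster swapping of \cite{She}. The small field $\lambda_n$ serves to screen the lateral boundary.

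Call a block \emph{heavy} if $f(Q)>1/4$. Define windows in the wall by $W_0:=\{0\}$ and
\[
W_k:=\{-w_k,\dots,w_k-1\}^D,\qquad w_k:=\lceil K\rceil^3\,2^{k(D+1)}\qquad(k\ge1).
\]
Let $H_k$ be the event that some $2^k$-block in $W_k$ is heavy. In particular $H_0=\{\sigma_0=-1\}$.

\begin{lemma}\label{compare}
Let $K$ be large, $k\ge0$, $n:=2^{k+1}$ and $\Lambda:=W_{k+1}\times\{0,\dots,n-1\}$. For every boundary condition $\xi$,
\[
\mu^\xi_\Lambda(H_k\setminus H_{k+1})\le e^{-an}.
\]
\end{lemma}

\begin{proof}
We take $N$ large and regard $\Lambda$ as a subset of the periodic slab of height $n$. Note that $|\Lambda|$ is bounded by a polynomial in $K$ and $n$, while $a$ is proportional to $K$.

Fix a $2^k$-block $Q\subset W_k$. On $\cR$, a heavy $n$-block is mixed, and if $Q$ is heavy then the $n$-block containing it is mixed. By Lemma \ref{gamma},
\begin{equation}\label{gam2}
\gamma(Q\text{ is heavy})\le e^{-2an},\qquad\gamma(H_{k+1})\le|\Lambda|e^{-2an}\le\frac12 .
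\end{equation}

\emph{Step 1: removing the constraint.} Let $\sigma$ and $\sigma'$ be independent, with laws $\mu^\xi_\Lambda$ and $\gamma$. Condition on $\sigma'$ outside $\Lambda$ and on $s:=(\sigma+\sigma')/2$ in $\Lambda$. What remains random is $\zeta:=\sigma=-\sigma'$ on the set $\cD:=\{x\in\Lambda:s_x=0\}$.

Let $\cS$ be the event that the configuration $\min(\sigma,\sigma')$ has $f\le1/2$ in every $n$-block of $W_{k+1}$. It is determined by $s$, and
\begin{equation}\label{incl}
\{\sigma\notin H_{k+1}\}\cap\{\sigma'\notin H_{k+1}\}\subset\cS .
\end{equation}
On $\cS$, the constraint $\sigma'\in\cR$ holds for every value of $\zeta$. The conditional law $\bP$ of $\zeta$ is then an unconstrained Ising measure on $\cD$. Its couplings are twice the original ones, and hence at most $2K$. Its field is $\lambda_n$ at every site, plus a term $J_{xy}(\xi_y-\sigma'_y)$ at $x$ for each edge $xy$ which leaves $\Lambda$, where $J_{xy}$ is the coupling of that edge.

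At the ceiling $\sigma'_y=-1$, so negative terms occur only on the lateral boundary. We represent each negative term by an edge to one frozen minus spin $\fg$. All the remaining fields are at least $\lambda_n$.

\emph{Step 2: screening the lateral boundary.} We add Edwards--Sokal bonds to $\bP$: given $\zeta$, an unbroken edge of coupling $j$ is open with probability $1-e^{-2j}$, independently of the others. Let $\cC$ be the open cluster of $\fg$.

For $0\le r\le R:=w_{k+1}/2$, let $\Lambda_r$ be the set of sites of $\Lambda$ at horizontal $\ell^\infty$ distance at most $r$ from $Q$. None of these sites is adjacent to $\fg$. Put $v(r):=\bE|\cC\cap\Lambda_r|$.

Fix $r<R$, and let $\cC_r$ be the cluster of $\fg$ formed with the edges that have no endpoint in $\Lambda_r$. Given $\cC_r$, the rest of the configuration is an Edwards--Sokal measure on $\cD\setminus\cC_r$. It is linked to the minus spins of $\cC_r$ only by the edges from $\cC_r$ to $\Lambda_r$. The number $Y$ of these edges is at most $|\cC\cap(\Lambda_{r+1}\setminus\Lambda_r)|$.

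Let $Z_-$ be the partition function of this conditional system, and let $Z_+$ be the one obtained when the spins of $\cC_r$ are set to $+1$. Flipping $\cC$ is a bijection between their configurations, and it multiplies the weight by at least $e^{2\lambda_n|\cC\setminus\cC_r|}$. Hence
\[
\bE\big[e^{2\lambda_n|\cC\cap\Lambda_r|}\bigm|\cC_r\big]\le Z_+/Z_-\le e^{4KY}.
\]
Jensen's inequality gives $\lambda_nv(r)\le2K\,(v(r+1)-v(r))$. Iterating this inequality,
\begin{equation}\label{screen}
\bP[\cC\cap Q\ne\emptyset]\le v(0)\le|\Lambda|\Big(1+\frac{\lambda_n}{2K}\Big)^{-R}\le|\Lambda|e^{-K^2n/8}\le e^{-2an}.
\end{equation}

\emph{Step 3: conclusion.} Given $\cC$, the spins outside $\cC$ form an Ising model with non-negative fields. So on that set $\zeta$ stochastically dominates $-\zeta$, that is, $\sigma$ dominates $\sigma'$. Being heavy is a decreasing event. By \eqref{screen}, on $\cS$,
\[
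\bP[Q\text{ is heavy for }\sigma]\le\bP[Q\text{ is heavy for }\sigma']+e^{-2an}.
\]
We integrate this over $\cS$ and use \eqref{incl}, independence and \eqref{gam2}:
\[
\tfrac12\,\mu^\xi_\Lambda\big(\{Q\text{ is heavy}\}\setminus H_{k+1}\big)\le\gamma(Q\text{ is heavy})+e^{-2an}\le2e^{-2an}.
\]
Summing over $Q$ gives the bound $4|\Lambda|e^{-2an}\le e^{-an}$.
\end{proof}

\subsection{Proof of Lemma \ref{key}}\label{proofkey}

Let $\varphi$ be $\sigma_0-1$ or $(\sigma_0-1)\sigma_1$. We have to show that $|\Delta(\varphi)|\le\eta\,\Delta(\sigma_1)$. In both cases $|\varphi|\le2$, and $\varphi$ vanishes outside $H_0$.

Since $\nu$ is of type $+$,
\[
\mu^+(H_k)\le\nu(H_k)\le2|W_k|e^{-3a2^k}\longrightarrow0\qquad(k\to\infty).
\]
So the events $E_k:=(H_0\cap\dots\cap H_k)\setminus H_{k+1}$ partition $H_0$, up to a set which is null for both states. Therefore
\[
\Delta(\varphi)=\sum_{k\ge0}\Delta(\varphi\ind_{E_k}).
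\]

Fix $k$, and let $n$ and $\Lambda$ be as in Lemma \ref{compare}. Both states are Gibbs states for the same parameters. Hence $\Delta(\varphi\ind_{E_k})=\Delta(G)$, where $G(\xi):=\mu^\xi_\Lambda(\varphi\ind_{E_k})$. The function $G$ depends only on the outer boundary $\partial\Lambda$, and $|G|\le2e^{-an}$ by Lemma \ref{compare}.

Under a monotone coupling of $\nu$ and $\mu^+$, the two spins at $y$ differ with probability $\Delta(\sigma_y)/2$. All sites of $\partial\Lambda$ have height at most $n$. By Lemma \ref{fe},
\[
|\Delta(\varphi\ind_{E_k})|\le2e^{-an}\sum_{y\in\partial\Lambda}\Delta(\sigma_y)\le4d\,|\Lambda|\,C^{n+1}e^{-an}\,\Delta(\sigma_1).
\]
Here $|\Lambda|=(2\lceil K\rceil^3n^{D+1})^Dn$, the constant $C$ does not depend on $K$, and $a$ is proportional to $K$. The sum over $k$ of the coefficients of $\Delta(\sigma_1)$ therefore tends to $0$ as $K\to\infty$. \qed

\medskip
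This completes the proof of Theorem \ref{main}.

\section{The prewetting line}\label{pw}

We define $\hpw(\lambda):=h_*(\beta,\lambda)$. We have shown that $\hpw(0)=\hw$, and the first point of Theorem \ref{prewet} is contained in Proposition \ref{hstar}. By FKG, $\hpw$ is non-decreasing.

Let $\lambda<\lambda'$. On the interval $(\hpw(\lambda),\hpw(\lambda'))$, the function $\pi^-(\cdot,\beta,\lambda)-\pi^-(\cdot,\beta,\lambda')$ has slope at least $1$. By \eqref{sandwich},
\[
0\le\hpw(\lambda')-\hpw(\lambda)\le\psi(\lambda')-\psi(\lambda),
\]
so $\hpw$ is continuous. The other two points rely on the following lemma.

\begin{lemma}\label{limit}
If $(h_k,\lambda_k)\to(\hw,0)$ and $h_k>\hpw(\lambda_k)$, then $\mu^-_{h_k,\lambda_k}\to\mu^+_{\hw}$.
\end{lemma}

\begin{proof}
A limit point $\nu$ is an invariant Gibbs state of type $+$ for the parameters $(\hw,\beta,0)$. Let $P_t:=(\hw+t,\beta-\vartheta t)$. By \eqref{sandwich}, $\pi^-(\cdot,\cdot,\lambda_k)$ converges uniformly to $\pi^-(\cdot,\cdot,0)$. Passing to the limit in \eqref{subg} and using \eqref{wetpath}, we get for $0<t\le T$,
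\begin{equation}\label{nuV}
\nu(V)\le\frac{\pi^-(P_t,0)-\pi^-(P_0,0)}t=\frac{\pi^+(P_t,0)-\pi^+(P_0,0)}t\le\mu^+_{P_t}(V).
\end{equation}

Let $\nu'$ be a limit point of $\mu^+_{P_t}$ as $t\downarrow0$. It is an invariant Gibbs state, and $\nu'(\sigma_0)$ is a subgradient of $\pi^+(\cdot,\beta,0)$ at $\hw$. By GHS, $h\mapsto\mu^+_h(\sigma_0)$ is concave on $[0,\infty)$, so it is continuous at $\hw>0$. The subgradient is therefore unique, and $\nu'(\sigma_0)=\mu^+_{\hw}(\sigma_0)$. Lemma \ref{fe} gives $\nu'=\mu^+_{\hw}$.

Now \eqref{nuV} yields $\Delta(V)\ge0$ for the state $\nu$. By \eqref{DV}, $\Delta(\sigma_1)=0$, and so $\nu=\mu^+_{\hw}$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{prewet}]
The second point follows from Lemma \ref{limit}, by choosing $h_k$ close enough to $\hpw(\lambda_k)$. In the rest of the proof, $\Delta$ refers to $\nu=\mu^-_{\hw}$.

We first show that $\inf_{z\ge1}\Delta(\sigma_z)>0$. Let $W$ be a large cube in the wall and $\Lambda:=W\times\{0,\dots,z-1\}$. For the parameters $(\hw,\beta,0)$, put
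\[
G(\xi):=\log\mu^\xi_\Lambda\big(e^{-\hw\sum_{x\in W}\sigma_x}\big).
\]
By Jensen's inequality, $\mu^-_{\hw}(G)\ge\frac9{10}\hw|W|$, while
\[
\mu^+_{\hw}(G)\le\log\mu^+_{\hw}\big(e^{-\hw\sum_{x\in W}\sigma_x}\big)\le0 .
\]
The last inequality holds because removing a field decreases a partition function whose fields are all non-negative. Flipping one boundary spin changes $G$ by at most $4\beta$ on the top of $\Lambda$, and by at most $4K$ on its sides. A monotone coupling gives
\[
\tfrac9{10}\hw|W|\le2\beta\,\Delta(\sigma_z)|W|+o(|W|).
\]
Hence $\Delta(\sigma_z)\ge9\hw/(20\beta)$ for every $z\ge1$.

Suppose now that the third point fails. Then there are $M>0$ and $\lambda_k\downarrow0$ such that $h_k:=\hw+M\lambda_k>\hpw(\lambda_k)$. Fix an integer $Z$. Let $\mu_k$ be the minimal Gibbs state with wall field $h_k$, and with the field $-\lambda_k$ acting only on the layers $1,\dots,Z$. Since $\mu^-_{h_k,\lambda_k}\le\mu_k\le\mu^+_{h_k}$, Lemma \ref{limit} gives $\mu_k\to\mu^+_{\hw}$.

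The model of $\mu_k$ is obtained from that of $\mu^-_{\hw}$ by adding to the exponent $\lambda_k$ times the horizontal translates of
\[
U:=M\sigma_0-\sum_{z=1}^Z\sigma_z .
\]
Convexity of the slab pressure gives $\mu_k(U)\ge\mu^-_{\hw}(U)$, as in \eqref{subg}. In the limit $k\to\infty$ this yields $\sum_{z=1}^Z\Delta(\sigma_z)\le2M$, which is false for $Z$ large.
\end{proof}

\appendix

\section{The surface tension in a slab}\label{app}

We prove Proposition \ref{slab} by holding the interface in place with a weak gravitational field. A vertical translation is then equivalent to a uniform change of the field. This gives a sum rule between the slope of the magnetization profile and the susceptibility, known in the theory of fluids from the work of Wertheim \cite{Wer}. A wide profile would force correlations of long range, which the sum rule forbids.

\subsection{Results borrowed from the random cluster model}

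We refer to \cite{Gri} for the FK representation. Let $B_k(x):=x+\{-k,\dots,k\}^d$ and $B_k:=B_k(0)$. Let $\phi^\xi_{B_k}$ be the FK-Ising measure with edge parameter $1-e^{-2\beta}$ and boundary condition $\xi$, where $\xi=0$ is free and $\xi=1$ is wired.

The box $B_k(x)$ is \emph{good} if the bonds inside it form a cluster, the \emph{crossing cluster}, which touches all its faces and contains every open path of the box of diameter at least $k$. If two such boxes with neighboring centers are good, their crossing clusters intersect.

For $d\ge3$ and $\beta>\beta_c$, the following bounds hold for all $k\ge1$:
\begin{align}
\phi^\xi_{B_{2k}}(B_k\text{ is not good})&\le e^{-ck}&&\text{for every }\xi,\label{pis}\\
|\phi^1_{B_{2k}}(A)-\phi^0_{B_{2k}}(A)|&\le Ce^{-ck}&&\text{for every event $A$ in }B_k.\label{dgr}
\end{align}
The first is due to Pisztora \cite{Pis} and Bodineau \cite{Bod}; see \cite[(3.1)]{DGR}. The second follows from the ratio weak mixing property of Duminil-Copin, Goswami and Raoufi \cite[Corollary 1.4]{DGR}, by conditioning on a closed or an open shell around $B_{2k}$.

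If $0$ is connected to $\partial B_k$ but not to $\partial B_{k+1}$, then $B_k$ or $B_k(e_1)$ is not good. Since $m^*$ is the density of the infinite cluster, \eqref{pis} and \eqref{dgr} give
\begin{equation}\label{arm}
\big|\phi^\xi_{B_{2k}}(0\leftrightarrow\partial B_k)-m^*\big|\le Ce^{-ck}\qquad\text{for every }\xi .
\end{equation}

\subsection{The interface in a weak gravitational field}

Let $L$ be large and $N\ge10L$, and put
\[
g:=L^{-d-1/2},\qquad u:=L^{1-d},\qquad r:=\lceil\log^2L\rceil,\qquad\ell:=\lfloor L/r\rfloor .
\]
Note that $r^dgL=o(u)$, and that $e^{-cr}$ is smaller than any power of $1/L$.

We work on $(\Z/N\Z)^D\times\{-2L,\dots,2L\}$, with all couplings equal to $\beta$ and the top layer frozen to $+1$. For $t\in[0,1]$, let $\bP_t$ be the Ising measure with the bottom layer frozen to $-1$ and the field $g(z+t)$ on layer $z$. Let $\bP_t^+$ be the one with the bottom layer frozen to $+1$ and the field $g|z+t|$. We set
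\[
m(z):=\bE_0[\sigma_z],\qquad p(z):=m^*-m(z).
\]

By symmetry, $m(0)=0$. If we translate $\bP_1$ upwards by one unit, we obtain the fields of $\bP_0$, with the minus bottom and the plus top both raised. So FKG gives
\begin{equation}\label{order}
m(z)\le\bE_t[\sigma_z]\le m(z+1)\qquad(0\le z\le L).
\end{equation}
In particular $p$ is non-increasing, and we have the sum rule
\begin{equation}\label{ward}
m(z+1)-m(z)\ge\bE_1[\sigma_z]-\bE_0[\sigma_z]=g\int_0^1\sum_y\Cov_t(\sigma_z,\sigma_y)\,dt ,
\end{equation}
in which every term is non-negative.

For $x$ at a height in $[0,L]$, the total absolute field in $B_{3r}(x)$ is at most $Cr^dgL=o(u)$. Comparing with plus boundary conditions on $B_{2r}(x)$ and using \eqref{arm}, we get
\begin{equation}\label{plus}
\bE^+_t[\sigma_z]\le m^*+u\qquad(0\le z\le L).
\end{equation}

\begin{lemma}\label{halving}
Let $L$ be large. If $0\le j\le L-3\ell$ and $p(j)\ge ru$, then $p(j+3\ell)\le p(j)/2$.
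\end{lemma}

\begin{proof}
Write $p:=p(j)$, and suppose that $p(j+3\ell)>p/2$. Fix $t\in[0,1]$.

We add Edwards--Sokal bonds as follows. The top and bottom layers are contracted to two terminals $\fg^+$ and $\fg^-$. The field at each site is represented by a ghost edge to the terminal which has the sign of $z+t$. The bonds of $\bP^+_t$ then have the FK law $\phi_t$ in which the two terminals are wired together. The bonds of $\bP_t$ have the law $\phi_t$ conditioned on the absence of an open path between the terminals.

Call $x$ \emph{bad} if $B_r(x)$ is not good. This event involves lattice edges only.

\emph{Step 1: there are few bad sites.} Let $S$ be the set of sites with height in $[j+\ell/2,j+3\ell]$, and let $X$ be the number of bad sites in $S$. We claim that
\begin{equation}\label{few}
\bE_t[X]\le Cr^dp\,N^D .
\end{equation}

Given the spins of layer $j$, the spins and lattice bonds strictly above it have the same law under $\bP_t$ and under $\bP^+_t$. Changing one spin of layer $j$ changes the density of this law by a factor at most $e^{4\beta}$. By \eqref{order} and \eqref{plus}, a monotone coupling of the two measures has on average at most $\frac12(p+u)N^D\le pN^D$ disagreements on layer $j$. By convexity, the relative entropy of $\bP_t$ with respect to $\bP_t^+$, restricted to the variables above layer $j$, is at most $4\beta pN^D$.

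Partition $S$ into at most $Cr^d$ classes, in each of which the boxes $B_{2r}(x)$ are disjoint. The ghost edges of such a box change the probabilities of its lattice bonds by a factor at most $2$. By \eqref{pis}, under $\phi_t$ a site is therefore bad with probability at most $2e^{-cr}$, given the status of the other sites of its class. The number $X'$ of bad sites in a class $S'$ thus satisfies $\log\bE_t^+[e^{X'}]\le4e^{-cr}|S'|$. The entropy inequality gives
\[
\bE_t[X']\le4\beta pN^D+4e^{-cr}|S'|.
\]
Summing over the classes proves \eqref{few}.

\emph{Step 2: correlations have long range.} Let $M:=\ell/r^{d+1}$, and fix $v\in\Z^d$ with $4r<|v|_\infty\le M$, together with a shortest lattice path from $0$ to $v$. Let $S_0$ be the set of sites with height in $[j+\ell,j+2\ell)$. For $x\in S_0$, put $y:=x+v$ and $U:=B_{2r}(x)\cup B_{2r}(y)$.

Let $\cG$ be the event that no site of $U$ or of the translated path from $x$ to $y$ is bad, and that no ghost edge at a site of $B_{3r}(x)\cup B_{3r}(y)$ is open. All these sites lie in $S$. By \eqref{few} and $u\le p/r$,
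\begin{equation}\label{avg}
\frac1{|S_0|}\sum_{x\in S_0}\bP_t[\cG^c]\le C(r^d+M)\frac{r^dp}\ell+Cr^dgL\le\frac{Cp}r .
\end{equation}

On $\cG$, the crossing clusters of the boxes $B_r(w)$, for $w$ in $U$ or on the path, all belong to one cluster. This cluster contains every $w\in U$ which is connected to $\partial B_r(w)$. In particular it contains every $w\in U$ which is connected to a terminal. So, $\bP_t$-almost surely on $\cG$, at most one terminal is connected to $U$.

Let $E_U$ be the set of lattice edges inside one of the two boxes of $U$. Let $\cN$ be the event that no ghost edge at $U$ is open, and that at most one terminal is connected to $U$ by open edges outside $E_U$. We have just seen that $\cG\subset\cN$ almost surely.

The event $\cN$ is determined by the edges outside $E_U$. On $\cN$, no configuration of $E_U$ can join the terminals, so the conditioning in $\bP_t$ has no effect on $E_U$. The conditional law of $E_U$ therefore dominates the product of the free measures of the two boxes. By \eqref{arm},
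\[
\bP_t\big[x\leftrightarrow\partial B_r(x),\ y\leftrightarrow\partial B_r(y)\big]\ge\big((m^*)^2-u\big)\,\bP_t[\cG].
\]
On $\cG$, these two connections imply $x\leftrightarrow y$. Now $\bE_t[\sigma_x\sigma_y]$ equals $\bP_t[x\leftrightarrow y]$ minus the probability that $x$ and $y$ are connected to opposite terminals. The latter event is contained in $\cG^c$. Hence
\[
\bE_t[\sigma_x\sigma_y]\ge(m^*)^2-u-3\,\bP_t[\cG^c].
\]
By \eqref{order} and our assumption, the means of $\sigma_x$ and $\sigma_y$ lie in $[0,m^*-p/2]$. With \eqref{avg}, we obtain for $L$ large
\[
\frac1{|S_0|}\sum_{x\in S_0}\Cov_t(\sigma_x,\sigma_{x+v})\ge\frac{m^*p}2-\frac{Cp}r\ge\frac{m^*p}4 .
\]

\emph{Step 3: contradiction.} There are at least $M^d$ admissible vectors $v$. Summing \eqref{ward} over $j+\ell\le z<j+2\ell$ gives
\[
p\ge m(j+2\ell)-m(j+\ell)\ge g\,\ell\,M^d\,\frac{m^*p}4 .
\]
But $g\ell M^d\ge cL^{1/2}r^{-(d+1)^2}$ tends to infinity, which is a contradiction.
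\end{proof}

\subsection{Proof of Proposition \ref{slab}}

We iterate Lemma \ref{halving} $\lfloor L/3\ell\rfloor\ge\lfloor r/3\rfloor$ times. Since $2^{-\lfloor r/3\rfloor}\le ru$ for $L$ large, we get $p(L)\le ru$. With \eqref{plus}, this gives
\[
\bE^+_0[\sigma_L]-\bE_0[\sigma_L]\le2ru .
\]

Let $A$ be the event that layer $L$ is entirely plus. Condition its spins to be plus one at a time, under both $\bP_0$ and $\bP_0^+$. By \eqref{leb}, the two conditional means of the next spin differ by at most $2ru$ at every step. The conditional probability of a plus spin is always at least $c$. Hence
\[
\log\frac{\bP^+_0[A]}{\bP_0[A]}\le Cru\,N^D .
\]

Let $Z^+$ and $Z$ be the partition functions of $\bP_0^+$ and $\bP_0$, and let $Z^+(A)$ and $Z(A)$ be their restrictions to $A$. The last bound reads
\[
\log\frac{Z^+(A)}{Z(A)}\le\log\frac{Z^+}Z+Cru\,N^D .
\]
Removing the gravitational field changes the logarithm of each of these partition functions by at most $CgL^2N^D$. Without the field, the two ratios are those which define $\tau_{3L}$ and $\tau_{4L}$. Letting $N\to\infty$, we find
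\[
\tau_{3L}-\tau_{4L}\le CgL^2+Cru\le CL^{3/2-d}.
\]

Finally, let $L_0$ be large and $L_{k+1}:=4\lfloor L_k/3\rfloor$. This sequence grows geometrically. Since $\tau_L$ is non-increasing, $\tau_{L_k}-\tau_{L_{k+1}}\le CL_k^{3/2-d}$. Summing over $k$ gives $\tau_{L_0}-\tau\le CL_0^{3/2-d}$. Small values of $L_0$ are covered by increasing $C$. \qed

\end{document}
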